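\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\ft}{\mathfrak t}
\newcommand{\ab}{\mathrm{ab}}\newcommand{\cyc}{\mathrm{cyc}}
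\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ver}{ver}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ETNC}{ETNC}\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Non-commutative main conjecture]{On the main conjecture for imaginary quadratic fields with equivariance over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field. For every prime $p$ we prove the non-commutative main conjecture for the towers $K(\ff p^\infty)$, regarded as Galois extensions of $\Q$. We also prove the equivariant Tamagawa number conjecture for $h^0(L)(r)$, for all $r\le 0$ and all Galois extensions $L/F$ of number fields inside $K^{\ab}$. The central step is a congruence at $p=2$, which we read off from the signs of real elliptic units.
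\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $K$ be an imaginary quadratic field. Johnson-Leung and Kings \cite{JLK} proved the Iwasawa main conjecture for $K$, one character at a time, for all primes $p$. Assuming that a $\mu$-invariant vanishes, they derived the equivariant version for the abelian group $\Gal(K(\ff p^\infty)/K)$. But if $\ff=\bar\ff$, the tower $K(\ff p^\infty)$ is Galois over $\Q$, and its units and class groups carry an action of a larger, non-abelian group. We treat the conjecture for this group and obtain two results.

The first (see \ref{mc}) is the non-commutative main conjecture for $K(\ff p^\infty)/\Q$. It holds for all $K$, all $\ff=\bar\ff$ and all $p$, without further hypothesis.

The second (see \ref{etnc}) is the equivariant Tamagawa number conjecture for the pair $(h^0(L)(r),\Z[\Gal(L/F)])$, for every $r\le0$ and every Galois extension $L/F$ of number fields with $L\subset K^{\ab}$. The field $F$ need not contain $K$. In the range $r\le 0$, this extends the theorem of Burns--Greither \cite{BG} and Flach \cite{Fl} from $\Q^{\ab}$ to $K^{\ab}$. It covers, for example, all $S_3$-extensions of $\Q$ that are not totally real. Positive twists $r$ are not treated here.

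Earlier work mostly concerns the abelian case $F=K$. Bley \cite{Bl} (for $r=0$) and Johnson-Leung \cite{JL} (for $r<0$) obtained results at split primes. Bullach and Hofer \cite{BH} settled $r=0$ for all split $p$, and for the other $p$ under a $\mu$-hypothesis. Bullach and Burns \cite{BB} proved the $p$-part for all $r\le0$ and $p>3$. For dihedral groups of order $2n$ with $n$ odd, Johnston and Nickel \cite{JN} passed from $K$ to $\Q$ by means of an injectivity result of Breuning \cite{Br}.

The passage from $K$ to $\Q$ is algebraic for all odd $p$ (see \ref{k1}). For $p=2$ one needs in addition a transfer congruence, of the kind introduced for totally real fields by Kato and by Ritter and Weiss \cite{RW}. In our situation the congruence has to compare elliptic units with Stickelberger elements. We use Tate's canonical class at the real places to turn it into a formula for the signs of real elliptic units. These signs are found by counting the poles of an elliptic function on a real interval. The model for this step is Flach's congruence modulo $2$ between cyclotomic units and Stickelberger elements \cite{Fl}.

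The argument needs the abelian case at all primes, including $2$ and $3$. We therefore include a proof of the $\mu$-hypothesis of \cite{JLK} and \cite{BH}. For split $p$ it is due to Gillard \cite{Gi}, Schneps \cite{Sc} and Oukhaba--Vigui\'e \cite{OV}. Certain self-dual components at inert $p$ are treated in \cite{BHKO}. We use Sinnott's method \cite{Si}, as Gillard and Schneps do, arranged so that ordinary reduction is not required.

Section 1 contains the algebra of reduced norms, and Section 2 recalls the Tamagawa number conjecture. Section 3 collects what we need about elliptic units. The results are stated in Section 4. The last three sections prove them, first over $K$, then over $\Q$, and finally for negative twists.

\section{Preliminaries}

\subsection{General notations}
All number fields are subfields of $\C$, and $c$ is complex conjugation. We write $\cO$ for the ring of integers of $K$, $d_K$ for its discriminant, $K(\fm)$ for the ray class field modulo $\fm$, and $\sigma_\fb$ for the arithmetic Artin symbol of an ideal $\fb$. The $\Z_p^2$-extension of $K$ is $K_\infty$, and $\Gamma=\Gal(K_\infty/K)$. If $\A^\times$ denotes the finite id\`eles of $K$, then $\Gal(K^{\ab}/K)=\A^\times/K^\times$. We write this isomorphism as $s\mapsto[s]$ and let it send uniformizers to geometric Frobenius elements.

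We fix a prime $p$ and an arbitrary isomorphism $\C\cong\C_p$. The generator $(e^{2\pi i/p^n})_n$ of $\Z_p(1)$ is denoted by $\tau$, and the cyclotomic character by $\cyc$.

If $L/\Q$ is finite Galois with $K\subset L\subset K^{\ab}$, we write
$$G=\Gal(L/\Q)=A\rtimes\langle c\rangle,\qquad A=\Gal(L/K).$$
The inclusion $L\subset\C$ defines a place $w_0$. The group $A$ permutes the archimedean places of $L$ simply transitively. Those fixed by $c$ form the orbit of $w_0$ under the subgroup $A^c$ of $c$-invariants.

\subsection{Reduced norms}
Let $R=\Z_p[A]$ and $\bar a=cac$. The invariants $R^+$ of this involution are central in $\Z_p[G]$ and contain the ideal $\ft=\{a+\bar a: a\in R\}$. For odd $p$ one has $\ft=R^+$. For $p=2$ one has
$$R^+/\ft=\F_2[A^c].$$
The transfer $G^{\ab}\to A^c$ sends $g\in A$ to $g\bar g$ and $c$ to $1$. It extends to a ring homomorphism $\ver:\Z_p[G^{\ab}]\to R^+$.

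An element $\xi$ of the centre $Z(\C_p[G])$ is given by its components $\xi_\chi$ at the irreducible characters. We extend $\chi\mapsto\xi_\chi$ multiplicatively to all characters. Let $\xi_{\ab}$ be the image of $\xi$ in $\C_p[G^{\ab}]$, and define $\xi_A\in\C_p[A]$ by $\psi(\xi_A)=\xi_{\Ind\psi}$ for all characters $\psi$ of $A$. Then $\xi_A$ is $c$-invariant. Every irreducible character is linear or induced from $A$, so $\xi_A$ and $\xi_{\ab}$ determine $\xi$.

The reduced norm of an endomorphism $\phi$ of a finitely generated $\C_p[G]$-module $M$ is given by $\Nrd(\phi)_\chi=\det(\phi\mid\Hom_G(V_\chi,M))$. For free $M$, Frobenius reciprocity gives $\Nrd(\phi)_A=\det_{\C_p[A]}\phi$. For $x\in\Z_p[G]$, we write $\Nrd(x)$ for the reduced norm of right multiplication by $x$. The basis $1,c$ shows that
\begin{equation}\label{norm}
\Nrd(a+bc)_A=a\bar a-b\bar b\qquad(a,b\in R).
\end{equation}

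\begin{lemma}\label{cong}
Let $\phi$ be an endomorphism of $\Z_p[G]^d$. Its characteristic polynomial over $R$ has coefficients in $R^+$, and
$${\det}_R\,\phi\equiv\ver(\det\phi_{\ab})\pmod{\ft}.$$
\end{lemma}

\begin{proof}
The first claim holds because $\phi$ commutes with the semilinear map $c$. For the second we may assume $p=2$. Extend $\ver$ to power series by $T\mapsto T^2$. We claim that
$${\det}_{R[[T]]}(1+T\phi)\equiv\ver\bigl(\det(1+T\phi_{\ab})\bigr)\pmod{\ft[[T]]}.$$
Elementary row and column operations over $\Z_2[G][[T]]$ change neither side, and they make $1+T\phi$ diagonal. So it suffices to treat a single element $a+bc$ with $a,b\in R[[T]]$. Modulo traces, $a\mapsto a\bar a$ is additive and therefore agrees with $\ver$. Thus the claim follows from \eqref{norm}. Now compare the coefficients of $T^{2d}$.
\end{proof}

\begin{proposition}\label{k1}
An element $\xi\in Z(\C_p[G])^\times$ lies in $\Nrd(\Z_p[G]^\times)$ if and only if
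$$\xi_A\in R^\times,\qquad\xi_{\ab}\in\Z_p[G^{\ab}]^\times,\qquad\xi_A\equiv\ver(\xi_{\ab})\pmod\ft.$$
\end{proposition}

\begin{proof}
The conditions are necessary by Lemma \ref{cong}. Conversely, units of $\Z_p[G^{\ab}]$ lift to the semilocal ring $\Z_p[G]$, so we may assume $\xi_{\ab}=1$. Then $\xi_A=1+a+\bar a$ for some $a\in R$. If $\psi$ is $c$-invariant, $\Ind\psi$ is a sum of two linear characters. Hence $1+2\psi(a)=1$, and $a$ maps to $0$ in $\Z_p[G^{\ab}]$. Put $x=1+a+ac$. Then $\Nrd(x)_{\ab}=1$ and
$$\Nrd(x)_A=(1+a)(1+\bar a)-a\bar a=\xi_A.$$
So $\Nrd(x)=\xi$. The element $x$ is a unit because its determinant over $R$ is one.
\end{proof}

\section{The Tamagawa number conjecture for $h^0(L)(-j)$}

\subsection{\'Etale cohomology}\label{etale}
Let $\ff=\bar\ff$ be a non-zero ideal of $\cO$ and put
$$\cG=\Gal(K(\ff p^\infty)/\Q)=\cA\rtimes\langle c\rangle,\qquad\Pi=\Z_p[[\cG]],\qquad\Omega=\Z_p[[\cA]].$$
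A \emph{layer} is a finite Galois extension $L/\Q$ with $K\subset L\subset K(\ff p^\infty)$. Let $S$ be a finite set of places of $\Q$ containing $\infty$ and the primes that ramify in the tower. For a layer $L$ and $j\ge0$ set
$$D_L(j)=R\Hom_{\Z_p}\bigl(R\Gamma_c(\cO_{L,S},\Z_p(-j)),\Z_p\bigr)[-2].$$
We use the following facts (see \cite{BF1}, and \cite[1.6.5]{FK} for the last one).

\begin{itemize}
\item[1)] $D_L(j)$ is a perfect complex of $\Z_p[G]$-modules, acyclic outside degrees $0$ and $1$. Artin--Verdier duality gives a triangle
$$R\Gamma(\cO_{L,S},\Z_p(1+j))[1]\to D_L(j)\to Y_L(j)[-1],$$
where $Y_L(j)=\Z_p[G]\otimes_{\Z_p[\langle c\rangle]}\Z_p(j)$ is the contribution of the archimedean places. We identify $Y_L(j)$ with $R$ by means of the generator $w_0\otimes\tau^{\otimes j}$.
\item[2)] For $j=0$ one has $H^0=\cO_{L,S}^\times\otimes\Z_p$. The group $H^1$ is an extension of $X_S\otimes\Z_p$ by the $p$-part of the $S$-class group, where $X_S$ is the group of divisors of degree zero on the places above $S$. Enlarging $S$ gives a morphism of complexes which induces the inclusions on units and on $X_S$. For large $S$, the complex is represented by Tate's canonical sequence \cite{Ta} tensored with $\Z_p$.
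\item[3)] For $j>0$ one has $H^0\otimes\Q_p=K_{2j+1}(L)\otimes\Q_p$ and $H^1\otimes\Q_p=Y_L(j)\otimes\Q_p$.
\item[4)] $D_\infty=R\varprojlim_LD_L(0)$ is perfect over $\Pi$, and $\Z_p[G]\otimes^{\mathbb L}_\Pi(D_\infty\otimes\Z_p(j))\cong D_L(j)$, compatibly with the triangles in 1).
\end{itemize}

\subsection{A presentation of the Iwasawa complex}\label{pres}
Choose a prime $\ell\notin S$ and let
$$M_\ell=\varprojlim_L(\cO_L/\ell)^\times\otimes\Z_p\cong\Pi/\Pi(1-\ell\,\mathrm{Frob}_\ell^{-1}).$$
This module has projective dimension one. For $Y_\infty=\varprojlim Y_L(0)$ and $i>0$ we therefore have $\Ext^i_\Pi(Y_\infty,M_\ell)=H^i(\langle c\rangle,M_\ell)=0$. So restriction to the primes above $\ell$ extends uniquely to a morphism $D_\infty\to M_\ell$. Define $C_\infty$ by the triangle
$$C_\infty\to D_\infty\to M_\ell.$$

At each layer, $C_\infty$ specializes to a complex with cohomology in degrees $0$ and $1$. Its $H^0$ is the $p$-completion of the $S$-units congruent to $1$ modulo $\ell$, and this is torsion free. Hence $C_\infty$ is represented by two finitely generated projective modules. They are isomorphic, by Dirichlet's unit theorem and Swan's theorem applied at a layer over which the tower is pro-$p$. After adding a projective module we obtain
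$$C_\infty\cong[P\xrightarrow{\ \phi\ }P],\qquad P\text{ free of finite rank over }\Pi.$$
We call this a \emph{presentation}. Let $\varpi:P\to Y_\infty$ be the induced surjection. Let $\phi_{L,j}$ be the endomorphism induced by $\phi$ on $P_{L,j}=\Z_p[G]\otimes_\Pi(P\otimes\Z_p(j))$. As an $R$-module, $P_{L,j}$ is the base change of $P$ along $\Omega\to R$, $g\mapsto\cyc(g)^{-j}g$.

\subsection{Review of the conjecture}\label{review}
After extending scalars to $\C_p$, the regulator is an isomorphism $\lambda:\ker\phi_{L,j}\to\coker\phi_{L,j}$. For $j=0$ it is $u\mapsto-\sum_w\log|u|_w\,w$, with normalized absolute values. For $j>0$ it is Beilinson's regulator. Let $\lambda_\infty=\varpi\lambda$, which takes values in $\C_p[A]$. It has the form
$$\lambda_\infty(u)=\sum_{\sigma\in A}\reg(\sigma u)\,\sigma^{-1},$$
where $\reg$ is the regulator at $w_0$.

Choose a $\C_p[G]$-linear retraction $\rho$ onto the kernel and a $\C_p[G]$-linear section $s$ of the map to the cokernel. Then
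$$\Phi_{L,j}=\phi_{L,j}+s\lambda\rho$$
is an automorphism of $P_{L,j}\otimes\C_p$. Its reduced norm does not depend on $\rho$ and $s$. Put $L_{S,\ell}(\chi,z)=\det(1-\ell^{1-z}\mathrm{Frob}_\ell\mid V_\chi)L_S(\chi,z)$. A star denotes the leading term, and $\check\chi$ is the contragredient of $\chi$.

\begin{definition}
The element $\xi(L,j)\in Z(\C_p[G])^\times$ has the components
$$\xi(L,j)_\chi=L^*_{S,\ell}(\check\chi,-j)/\Nrd(\Phi_{L,j})_\chi.$$
\end{definition}

These components are unchanged under inflation to a larger layer.

For a Galois extension $L/F$, let $\ETNC(L/F,-j)$ denote Conjecture 4 of \cite{BF2} for $h^0(L)(-j)$ and $\Z[\Gal(L/F)]$. It asserts the vanishing of an element $T\Omega$ in a relative $K_0$-group. This can be tested at all primes $p$ and all isomorphisms $\C\cong\C_p$. For a layer $L$ and $F=\Q$, the image of $T\Omega$ in
$$K_0(\Z_p[G],\C_p[G])=Z(\C_p[G])^\times/\Nrd(\Z_p[G]^\times)$$
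is the class of $\xi(L,j)$, up to sign and the duality involution (see \cite{Bu1}, \cite{Bu3}; the factor at $\ell$ cancels against $M_\ell$). In particular this class does not depend on $\ff$, $S$, $\ell$ or the presentation.

The element $T\Omega$ is compatible with passage to subgroups and quotients \cite[Prop.~4.1]{BF2}. So the conjecture is inherited by subextensions. Moreover, its $p$-parts for $L/K$ and for $(L\cap\Q^{\ab})/\Q$ say that $\xi(L,j)_A\in R^\times$ and $\xi(L,j)_{\ab}\in\Z_p[G^{\ab}]^\times$, respectively. We use two known cases.

\begin{theorem}[\cite{BG}, \cite{Fl}]\label{bgf}
If $L/\Q$ is abelian, then $\ETNC(L/\Q,-j)$ holds for all $j\ge0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem B]{BH}}]\label{bh}
Let $L/K$ be finite abelian. Suppose that the inverse limit of the $p$-class groups in $LK_\infty/L$ has $\mu$-invariant zero over $\Z_p[[\Gal(LK_\infty/L)]]$. Then the $p$-part of $\ETNC(L/K,0)$ holds.
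\end{theorem}

\section{Elliptic units}

\subsection{Review}
We follow \cite[\S15]{Ka}; see also \cite[II.2]{dS} and \cite[3.3]{JLK}. Let $E$ be an elliptic curve with complex multiplication by $\cO$, and let $\fa$ be prime to $6$. There is a unique function $\theta_\fa$ on $E$ that has divisor $\N\fa\cdot(0)-E[\fa]$ and is invariant under the norms $[b]_*$ for all integers $b$ prime to $\fa$. For $E=\C/\fc$ we write it as $\theta_\fa(z;\fc)$. If $z\in K/\fc$ is not killed by $\fa$, the main theorem of complex multiplication gives
\begin{equation}\label{rec}
[s]\,\theta_\fa(z;\fc)=\theta_\fa(sz;s\fc)\qquad(s\in\A^\times).
\end{equation}
For $\fm\ne\cO$ prime to $\fa$, the value $\theta_\fa(1;\fm)$ lies in $K(\fm)$. It is a unit if $\fm$ has two distinct prime factors. If $\cO^\times$ injects into $(\cO/\fm)^\times$ and $\fq\mid\fm$, it is the norm of $\theta_\fa(1;\fm\fq)$.

\subsection{Real elliptic units}\label{real}
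Let $N$ be a positive multiple of $12p\,d_K$, and let $\ell\nmid N$ be a prime that is inert in $K$. We take $\ff=N\cO$, $L=K(N)$ and $S=\{\infty\}\cup\{q\mid N\}$. For an integer $b$ prime to $N$ write $\sigma_b=\sigma_{b\cO}$. These elements form a subgroup
$$H_N\cong(\Z/N)^\times/\{\pm1\}$$
of $A^c$. Define
$$u_N=\theta_\ell(1/N;\cO),\qquad\varepsilon_N=\sigma_\ell^{-1}(u_N)^{-1}.$$
These are units of $L$, and $\sigma_bu_N=\theta_\ell(b/N;\cO)$. The $\varepsilon_{Np^n}$ are norm compatible. For a real element $u\in L^\times$ put
$$\sgn(u)=\sum_{\sigma\in A^c,\ \sigma u<0}\sigma^{-1}\in\F_2[A^c].$$
For $x\in\R/\Z$ with $\ell x\neq0$ let $h(x)=\lfloor\ell\{x\}\rfloor-(\ell-1)/2$, where $\{x\}$ is the fractional part. Then $h(-x)=-h(x)$, so we can define
$$V_N=\sum_{b\in(\Z/N)^\times/\pm1}h(b/N)\,\sigma_{\ell b}^{-1}\in\F_2[H_N].$$

\begin{lemma}\label{signs}
The unit $\varepsilon_N$ is real and congruent to $1$ modulo $\ell$. The part of $\sgn(\varepsilon_N)$ supported on $H_N$ is $V_N+e\sum_{\sigma\in H_N}\sigma$ for some $e\in\F_2$.
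\end{lemma}

\begin{proof}
At any place above $\ell$, take a smooth model of $\C/\cO$ over a discrete valuation ring. If $\theta_\ell$ has order $m$ along the special fibre, then $[2]_*\theta_\ell=\theta_\ell$ gives $4m=m$, so $m=0$. The special fibre is supersingular. Hence $\theta_\ell$ reduces to a function with trivial divisor, that is, to a constant $\kappa\ne0$. Invariance under $[2]_*$ and $[3]_*$ gives $\kappa^4=\kappa^9=\kappa$, so $\kappa=1$. The point $1/N$ has non-zero reduction, and the congruence follows.

By uniqueness, $\theta_\ell(x;\cO)$ is real for real $x$. On the interval $(0,1)$ it has no zeros, and it has simple poles exactly at the points $k/\ell$. So its sign there is $(-1)^{h(x)+e}$ for a constant $e$. Finally, $\sigma_{\ell b}\varepsilon_N=\theta_\ell(b/N;\cO)^{-1}$.
\end{proof}

Let $\langle b\rangle\in\Gal(\Q(\mu_N)/\Q)$ correspond to $b\in(\Z/N)^\times$. The Stickelberger element, whose value at $\chi$ is $L_{S,\ell}(\chi^{-1},0)$, is
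\begin{equation}\label{stick}
(1-\ell\langle\ell\rangle^{-1})\sum_b\Bigl(\frac12-\Bigl\{\frac bN\Bigr\}\Bigr)\langle b\rangle^{-1}=\sum_bh(b/N)\langle\ell b\rangle^{-1}.
\end{equation}
It follows that $V_{2N}$ projects to $V_N$. The next lemma is a form of Ferrero's theorem \cite{Fe}.

\begin{lemma}\label{nzd}
The element $V=(V_{2^nN})_n$ is not a zero divisor in $\varprojlim_n\F_2[H_{2^nN}]$.
\end{lemma}

\begin{proof}
Let $M$ be the odd part of $N$. The ring is $\F_2[(\Z/M)^\times][[1+4\Z_2]]$, and it embeds into the Artinian ring $\F_2((T))[(\Z/M)^\times]$. So it suffices to show that $\chi(V)\ne0$ for every $\chi:(\Z/M)^\times\to\bar\F_2^\times$. At level $2^nM$, up to multiplication by a group element, the coefficients of $\chi(V)$ are the values of the step function
$$x\mapsto\sum_{m\in(\Z/M)^\times}\chi(m)^{-1}h(m/M+x)$$
at the points $a/2^n$ with $a\equiv1\pmod4$. At $x=1/\ell-1/M$ the term $m=1$ jumps by $1$, and no other term jumps. So the function is non-zero on some open interval. This interval contains such a point $a/2^n$ once $n$ is large.
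\end{proof}

\subsection{Relation to $L$-values}
We keep the notation of \ref{real}. In terms of the partial zeta functions of $K$ modulo $N$, put
$$\Theta(z)=(1-\ell^{2-2z}\sigma_\ell^{-1})\sum_{\sigma\in A}\zeta_N(\sigma,z)\sigma^{-1}.$$
Then $\psi(\Theta(z))=L_{S,\ell}(\Ind\psi^{-1},z)$. For $j\ge 0$ let $\varepsilon_N(j)\in H^1(\cO_{L,S},\Z_p(1+j))$ be the Soul\'e twist
$$\varepsilon_N(j)=\varprojlim_n\cores_{K(Np^n)/L}(\varepsilon_{Np^n}\otimes\tau^{\otimes j}\bmod p^n).$$

Fix $j\ge1$. Let $E$ be an elliptic curve over a number field $F$, and let $t\in E(F)$ have exact order $N$. Beilinson \cite{Be} attaches to $(E,t)$ a motivic class $\Eis(E,t)\in H^1(F,\Sym^{2j}h_1(E)(1))$, which is compatible with isomorphisms and base change. We need its realizations only up to scalars.

\begin{theorem}[Beilinson, Deninger, Kings]\label{eis}\mbox{}
\begin{itemize}
\item[a)] {\rm(\cite[Theorem 4.7.1]{Ki})} The $p$-adic realization of $\ell^2\Eis(E,t)-\ell^{-2j}\Eis(E,\ell t)$ is a non-zero rational multiple of
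$$\varprojlim_n\sum_{p^nx=t}\theta_\ell(x)\otimes(Nx)^{\otimes2j}.$$
Here the sum denotes the trace from the finite \'etale $F$-scheme of these points $x$.
\item[b)] {\rm(\cite{Be}, \cite{De})} Suppose that $(E,t)=(\C/\fc,z)$ at a complex embedding. The regulator of $\Eis(E,t)$ at this embedding lies in $\Sym^{2j}H_1(E(\C),\R)=\Sym^{2j}_\R\C$. Its image under the linear form $v^{\otimes2j}\mapsto(|v|^2/\vol\fc)^j$ equals
$$\mathcal E_j(z,\fc)=(\vol\fc)^{j+1}\sum_{0\ne\gamma\in\fc}\frac{\exp(2\pi i\,\mathrm{Im}(z\bar\gamma)/\vol\fc)}{|\gamma|^{2j+2}}$$
times a constant depending only on $j$ and $N$. Here $\vol\fc$ is the area of $\C/\fc$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{lvalues}
One has $\lambda_\infty(\varepsilon_N)=\Theta'(0)$. For $j\ge1$ one has $\lambda_\infty(\varepsilon_N(j))\in\C_p\cdot\Theta'(-j)$.
\end{proposition}

\begin{proof}
Kronecker's second limit formula reads
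$$-\log|\sigma u_N|^2=\ell^2\zeta_N'(\sigma,0)-\zeta_N'(\sigma\sigma_\ell,0).$$
This gives the first claim.

Let $j\ge1$, and let $(E,t)$ be the canonical model over $L$ of $(\C/N\cO,1)$ \cite[15.3]{Ka}. The Weil pairing gives a symmetric form $(x,y)\mapsto e(x,\sqrt{d_K}\,y)$. Its $j$-th power is a morphism of motives $\Sym^{2j}h_1(E)\to\Q(j)$. Let $\beta\in K_{2j+1}(L)\otimes\Q$ be the image of $\Eis(E,t)$. The image of $\Eis(E,\ell t)$ is then $\sigma_\ell\beta$.

Since $p\mid N$, the scheme $\{p^nx=t\}$ is the spectrum of $K(Np^n)$. At its point $x=p^{-n}$ we have $\theta_\ell(x)=u_{Np^n}$, and the points $Np^{-n}$ form an $\cO\otimes\Z_p$-generator of $T_pE$. By \ref{eis} a), the Soul\'e twist of $(u_{Np^n})_n$ is thus a scalar multiple of $(\ell^2-\ell^{-2j}\sigma_\ell)\beta$. As $\cyc(\sigma_\ell)=\ell^2$, it follows that
$$\varepsilon_N(j)\in\Q_p\cdot(1-\ell^{2+2j}\sigma_\ell^{-1})\beta.$$

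The conjugate of $(E,t)$ by $\sigma_\fb$ is $(\C/\fc,1)$ with $\fc=N\fb^{-1}$. On its homology our form is $|v|^2/\vol\fc$ times a constant independent of $\fb$. By \ref{eis} b), $\reg(\sigma_\fb\beta)$ is proportional to $\mathcal E_j(1,\fc)$ as a function of $\fb$. The same is true of $\zeta'_N(\sigma_\fb,-j)$, with a non-zero factor. Indeed,
$$\zeta_N(\sigma_\fb,z)=\Bigl(\frac{\vol\fc}{\vol N\cO}\Bigr)^z\sum_{\gamma\in\fc}|1+\gamma|^{-2z},$$
and one applies the functional equation of this Epstein zeta function.
\end{proof}

\subsection{Independence modulo $p$-th powers}
Let $\fp$ be a prime of $K$ above $p$, and let $k=\bar\F_p$.

\begin{lemma}\label{sinnott}
Let $\bar E/k$ be an elliptic curve with an action of $\cO$ that extends to an action of $\cO_\fp$ on the formal group $\hat E$. Let $x_1,\dots,x_r\in\cO_\fp^\times$ be distinct modulo $K^\times$, and let $g_1,\dots,g_r\in k(\bar E)$ be regular at $0$. If $\sum g_i\circ[x_i]=0$ on $\hat E$, then every $g_i$ is constant.
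\end{lemma}

\begin{proof}
Let $X$ be a parameter of $\hat E$, and let $B\subset\bar E^r$ be the Zariski closure of the $k[[X]]$-valued point $\iota(X)=([x_i]X)_i$. It is integral and contains $0$. As $k[[X]]\otimes_kk[[Y]]$ injects into $k[[X,Y]]$, the point $(\iota(X),\iota(Y))$ is dense in $B\times B$. Since $\iota$ is a homomorphism, $B-B\subset B$. So $B$ is an abelian subvariety, and each projection $\pi_i:B\to\bar E$ is surjective.

For $i\ne i'$ the map $(\pi_i,\pi_{i'}):B\to\bar E^2$ is also surjective. Otherwise $a\pi_i=b\pi_{i'}$ for some non-zero $a,b\in\End\bar E$. Then $x_{i'}/x_i=b^{-1}a$ in the division algebra $\End(\hat E)\otimes\Q$. This element lies in $\End(\bar E)\otimes\Q$ and commutes with $K$. Hence it lies in $K$, contrary to the assumption.

We have $\sum g_i\circ\pi_i=0$ on $B$. Suppose that $g_i$ has a pole at $y$, and let $Z$ be a component of $\pi_i^{-1}(y)$. For $i'\ne i$ the fibres of $(\pi_i,\pi_{i'})$ have codimension two, so $\pi_{i'}$ is not constant on the divisor $Z$. Thus $g_i\circ\pi_i$ is the only term with a pole along $Z$. This is a contradiction.
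\end{proof}

\begin{proposition}\label{indep}
Let $\fg\ne\cO$ be prime to $\fp$, and let $\fa\ne\cO$ be prime to $6p\fg$. Put $L_n=K(\fg\fp^n)$, and let $\Delta$ be the torsion subgroup of $\Gal(K(\fg\fp^\infty)/K)$. For large $n$, the elements $\delta\,\theta_\fa(1;\fg\fp^n)$, $\delta\in\Delta$, are linearly independent in $L_n^\times\otimes\F_p$.
\end{proposition}

\begin{proof}
We first describe the conjugates. The Galois group is $\A^\times/K^\times U$, where $U$ consists of the unit id\`eles $s\equiv1\pmod\fg$ with $s_\fp=1$. The $\fp$-component defines a homomorphism $\Delta\to K_\fp^\times/K^\times$. An element of its kernel is represented by an $s$ with $s_\fp=1$. Some power of $s$ lies in $K^\times U$, hence in $U$, so $s$ is a unit id\`ele. The kernel is therefore $(\cO/\fg)^\times$.

Choose representatives $[s_1],\dots,[s_r]$ of $\Delta/(\cO/\fg)^\times$ such that $s_i\equiv1\pmod\fg$ and such that $\fc_i=s_i^{-1}\cO$ is integral and prime to $\fa\fg p$. The units $x_i=(s_i)_\fp$ are distinct modulo $K^\times$. Let $E=\C/\cO$, and let $t$ and $y_n$ generate $E[\fg]$ and $E[\fp^n]$. We may replace $\theta_\fa(1;\fg\fp^n)$ by its conjugate $\theta_\fa(t+y_n;\cO)$. By \eqref{rec}, the $\Delta$-conjugates of the latter are the units $f_{i,b}(x_iy_n)$, where
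$$f_{i,b}(z)=\theta_\fa(z+bt;\fc_i^{-1}),\qquad b\in(\cO/\fg)^\times.$$
The function $f_{i,b}$ on $E$ does not depend on $n$. Its divisor is the translate by $-bt$ of $\N\fa\cdot E[\fc_i]-E[\fa\fc_i]$.

Next we take logarithmic derivatives. Let $\cK$ be the completed maximal unramified extension of $K_\fp$, with ring of integers $W$. The curve $E$ has a smooth model over $W$: inertia acts on any model through a character with values in $\cO^\times$ \cite[Theorem 6]{ST}, and this character can be twisted away. The torsion prime to $\fp$ is \'etale. So it is $\cK$-rational and injects into the reduction $\bar E$. The formal group is a Lubin--Tate $\cO_\fp$-module, with parameter $X$, say. Hence $X(y_n)$ is a root of an Eisenstein polynomial of degree $e_n=\N\fp^{n-1}(\N\fp-1)$. The field $\cK_n=\cK(y_n)$ contains $L_n$, and
$$\cO_{\cK_n}/\fp\cO_{\cK_n}=k[X]/(X^{e_n}).$$
For $n\ge2$ we have $p\mid e_n$, so $d/dX$ is a derivation of this ring. Thus $v\mapsto v'/v$ is a homomorphism on $\cO_{\cK_n}^\times$ that kills $p$-th powers.

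The divisor of $f_{i,b}$ does not meet the zero section, and its values $f_{i,b}(x_iy_n)$ are units. So its expansion at $0$ lies in $W[[X]]^\times$. Write $d\log\bar f_{i,b}=g_{i,b}\,\omega$, where $\omega$ is an invariant differential on $\bar E$.

Suppose that the proposition fails. As $\F_p^\Delta$ is finite, one non-trivial relation $(m_{i,b})$ holds for infinitely many $n$. Since $e_n\to\infty$, we obtain
$$\sum_ig_i\circ[x_i]=0,\qquad g_i=(x_i\bmod\fp)\sum_bm_{i,b}\,g_{i,b}.$$
By Lemma \ref{sinnott} each $g_i$ is constant. But $g_{i,b}$ is regular outside $E[\fa\fc_i]-bt$, and it does have a pole there, because $\bar f_{i,b}$ has simple poles. For fixed $i$ these sets are disjoint. So all $m_{i,b}$ vanish, a contradiction.
\end{proof}

\section{Statement of the main results}

\subsection{The $\Pi$-main-conjecture}
Let $p$ be any prime, and let $\ff=\bar\ff$, $S$ and $\ell$ be as in \ref{etale} and \ref{pres}.

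\begin{theorem}[Non-commutative Main Conjecture]\label{mc}
The complex $C_\infty$ has a presentation $[P\xrightarrow{\phi}P]$ over $\Pi=\Z_p[[\Gal(K(\ff p^\infty)/\Q)]]$ such that
$$\Nrd(\Phi_{L,0})_\chi=L^*_{S,\ell}(\check\chi,0)$$
for every layer $L$ and every character $\chi$ of $\Gal(L/\Q)$.
\end{theorem}

A presentation trivializes the determinant of $C_\infty$ over $\Pi$. The theorem therefore provides a zeta isomorphism, in the sense of \cite{HK} and \cite{FK}, that interpolates the leading terms of all Artin $L$-functions of the tower.

\begin{remark}
Restricted to $\Omega$, the theorem says that the elliptic units give a basis of the determinant (see \ref{unit}). This is the $\Omega$-main-conjecture of \cite[Theorem 5.7]{JLK}.
\end{remark}

\subsection{The Tamagawa number conjecture}

\begin{theorem}\label{etnc}
Let $L/F$ be a Galois extension of number fields with $L\subset K^{\ab}$. Then $\ETNC(L/F,r)$ holds for every integer $r\le0$.
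\end{theorem}

By \cite{Bu1}, the case $r=0$ has the following consequence.

\begin{corollary}
The lifted root number conjecture and Chinburg's $\Omega(3)$-conjecture hold for all such $L/F$.
\end{corollary}

Examples with $F=\Q$ are the ring class fields of $K$, the division fields of elliptic curves over $\Q$ with complex multiplication, and all dihedral extensions in which $c$ is a reflection.

\section{Proof over $K$}

In this section $\ff$ is any non-zero ideal, and $\Omega$ is the Iwasawa algebra of $\cA=\Gal(K(\ff p^\infty)/K)$. The following statement is Conjecture 5.5 of \cite{JLK}.

\begin{proposition}\label{mu}
For every height one prime $\fq$ of $\Omega$ that contains $p$, one has $H^2(\cO[1/p\ff],\Omega(1))_\fq=0$.
\end{proposition}

\begin{proof}
Let $\chi$ be a character of $\cA$ of finite order prime to $p$. Let $k_\chi$ be the residue field of $\Z_p[\chi]$, and put $\Lambda=\Z_p[\chi][[\Gamma]]$ and $\bar\Lambda=\Lambda/p$. For a quotient $M$ of $\Lambda$, with its tautological Galois action, write $H^i(M)=H^i(\cO[1/p\ff],M(\chi)(1))$. Every $\fq$ is the kernel of the $\chi$-twisted map $\Omega\to\bar\Lambda$ for some such $\chi$, and $H^2$ commutes with base change. By Nakayama's lemma it suffices to prove $H^2(\Lambda)_{(p)}=0$.

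No prime splits completely in $K_\infty$. So, by the localization sequence, enlarging $\ff$ can only enlarge $H^2(\Lambda)$. We may thus assume that $\ff=\fg\fp^m$ is divisible by $p$ and by the conductor of $\chi$, that $\fp\nmid\fg$, and that $\cO^\times$ injects into $(\cO/\fg)^\times$. Choose $\fa\ne\cO$ prime to $6\ff$. Twisting the units $\theta_\fa(1;\ff p^n)$ by $\chi$ and taking corestrictions gives a class $z\in H^1(\Lambda)$. By \cite[Theorem 5.2 and Corollary 5.3]{JLK}, the module $H^1(\Lambda)$ has rank one and $H^2(\Lambda)$ is torsion, and the characteristic ideal of $H^2(\Lambda)$ divides that of $H^1(\Lambda)/\Lambda z$. We show that $z$ generates $H^1(\Lambda)_{(p)}$.

Take $L_n$ and $\Delta$ as in Proposition \ref{indep}, with $n$ large. The field $L_n^\Delta$ lies in $K_\infty$. Project $z$ to this field, reduce modulo $p$ and restrict to $L_n$. The result is
$$\sum_{\delta\in\Delta}\delta\,\theta_\fa(1;\fg\fp^n)\otimes\chi(\delta)\in L_n^\times\otimes k_\chi,$$
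which is non-zero by that proposition. So the image $\bar z$ of $z$ in $H^1(\bar\Lambda)$ is non-zero.

For any $f\in\bar\Lambda$, the module $\bar\Lambda/f$ has no non-zero finite submodule, because $\bar\Lambda$ is regular of dimension two. An element of $H^0(\bar\Lambda/f)$ is fixed by an open subgroup of $\Gamma$, and so it generates a finite submodule. Hence $H^0(\bar\Lambda/f)=0$. It follows that $H^1(\bar\Lambda)$ is torsion free over $\bar\Lambda$ and, taking $f=0$, that $H^1(\Lambda)$ has no $p$-torsion. Therefore $H^1(\Lambda)_{(p)}$ is free of rank one over the discrete valuation ring $\Lambda_{(p)}$. Since $\bar z$ is not torsion, $z$ is not divisible by $p$ in this module. So $z$ is a generator.
\end{proof}

\begin{corollary}\label{overK}
$\ETNC(L/K,0)$ holds for every finite abelian extension $L/K$.
\end{corollary}

\begin{proof}
Fix $p$. We may assume that $L=K(\ff)$, with $\ff$ so divisible that $LK_\infty=K(\ff p^\infty)$. The limit of the $p$-class groups of the rings of $p\ff$-integers embeds into $H^2(\cO[1/p\ff],\Omega(1))$, so it has $\mu=0$. It is the quotient of the limit of the full $p$-class groups by an image of $\bigoplus_{v\mid p\ff}\Z_p[[\cA/\cA_v]]$. This module also has $\mu=0$, because the decomposition groups $\cA_v$ are infinite. Now apply Theorem \ref{bh}.
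\end{proof}

\section{Proof of the $\Pi$-main-conjecture}

\subsection{Preliminary reductions}\label{red}
Theorem \ref{mc} follows from the case $r=0$ of Theorem \ref{etnc}. To see this, start with any presentation. For each layer $L$, consider the set of $x\in\Pi^\times$ whose image in $\Z_p[G]$ has reduced norm $\xi(L,0)$. These sets are non-empty and compact, and they decrease as $L$ grows. So some $x$ lies in all of them. Precomposing $\phi$ with $\mathrm{diag}(x,1,\dots,1)$ gives the required presentation.

By functoriality it suffices to prove Theorem \ref{etnc} for the extensions $K(N)/\Q$. From now on we use the notation of \ref{real} and write $\xi=\xi(L,0)$. By Corollary \ref{overK} and Theorem \ref{bgf},
$$\xi_A\in R^\times\qquad\text{and}\qquad\xi_{\ab}\in\Z_p[G^{\ab}]^\times.$$
For odd $p$, Proposition \ref{k1} now gives $\xi\in\Nrd(\Z_p[G]^\times)$. For $p=2$ it remains to show that
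$$o_N=\xi_A\cdot\ver(\xi_{\ab})^{-1}\bmod\ft\ \in\F_2[A^c]^\times$$
equals $1$.

\subsection{Elliptic units as cofactors}\label{cramer}
In this subsection $p$ is arbitrary. Expressing Stark elements by minors of a presentation is a technique of Burns \cite{Bu2}.

We may assume that $P$ has a basis $e_1,\dots,e_d$ with $\varpi(e_1)=w_0$ and $\varpi(e_i)=0$ for $i>1$. To achieve this, add a free summand of rank one on which $\phi$ is the identity. Add a lift of $w_0$ to its generator, and subtract multiples of the result from the old basis. This does not change $\Nrd(\Phi_{L,j})$.

Let $\delta$ be the $\Pi$-linear endomorphism of $P$ with $\delta(e_1)=(1-c)e_1$ and $\delta(e_i)=e_i$ for $i>1$. Its image is $\ker\varpi$, which contains the image of $\phi$. Since $P$ is free, we can write
$$\phi=\delta\circ\alpha,\qquad\alpha\in\End_\Pi(P).$$
Let $\alpha^*$ be the adjugate of $\alpha$ over $\Omega$. It is a polynomial in $\alpha$ with $c$-invariant coefficients, so it is $\Pi$-linear. Define
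$$\eta=\alpha^*\bigl((1+c)e_1\bigr).$$
Then $\phi(\eta)=\det_\Omega(\alpha)(1+c)(1-c)e_1=0$. Let $\eta_{L,j}$ be the image of $\eta$ in $P_{L,j}$.

\begin{lemma}\label{det}
Let $\psi$ be a character of $A$. If the $\psi$-part of $\coker\phi_{L,j}\otimes\C_p$ has dimension one, then
$$\psi(\Nrd(\Phi_{L,j})_A)=\psi(\lambda_\infty(\eta_{L,j})).$$
Otherwise the $\psi$-part of $\eta_{L,j}$ is zero.
\end{lemma}

\begin{proof}
Use the $\Omega$-basis $(1+c)e_1,e_1,e_2,ce_2,\dots,e_d,ce_d$ of $P$. The coordinates of $\eta$ are the cofactors of the first row of $\alpha$. Let $\nu$ be the $\Omega$-linear map with $\nu((1+c)e_1)=e_1$ and $\nu(e_1)=(1-c)e_1$ that fixes the other basis vectors. It has determinant $1$. The matrix of $\nu^{-1}\phi$ is that of $\alpha$ with the first row replaced by zero.

Now pass to the $\psi$-part of $P_{L,j}\otimes\C_p$. If the cokernel has dimension at least two, the other rows of $\alpha$ are dependent, so all the cofactors vanish. If it has dimension one, $\varpi$ identifies it with $\C_p$, and we can compute the determinant of $\Phi_{L,j}$ with the section $1\mapsto e_1$. The matrix of $\nu^{-1}\Phi_{L,j}$ is then that of $\alpha$ with the first row replaced by the linear form $\lambda_\infty\rho$. Expand along this row.
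\end{proof}

\begin{corollary}\label{unit}
One has $\varepsilon_N=\xi_A\,\eta_{L,0}$ in $\ker\phi_{L,0}$.
\end{corollary}

\begin{proof}
By Lemma \ref{signs}, $\varepsilon_N$ lies in this torsion free module. So it suffices to compare $\psi$-parts. The dimension in Lemma \ref{det} is the order of vanishing of $\psi(\Theta(z))$ at $z=0$. If it is one, then $\lambda_\infty$ is injective on the $\psi$-part. It maps both sides to $\psi(\Theta'(0))$, by Proposition \ref{lvalues} and Lemma \ref{det}. If it is larger, the right side vanishes and $\psi(\Theta'(0))=0$. The left side then vanishes too, because $\varepsilon_N$ is a global unit and $\lambda_\infty$ is injective on $\cO_L^\times\otimes\C_p$.
\end{proof}

\subsection{Proof for $p=2$}
Let $p=2$. We work at the layer $L$ with $j=0$, and we drop these subscripts from $P$, $\phi$ and $\alpha$.

\begin{lemma}\label{tate}
Let $u\in\cO_{L,S}^\times$ be real and congruent to $1$ modulo $\ell$. Suppose that $u=(1+c)v$ and $\phi(v)=(1-c)v'$ with $v,v'\in P$. Then $\varpi(v')$ lies in $R^+$, and its class modulo $\ft$ is $\sgn(u)$.
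\end{lemma}

\begin{proof}
All Tate cohomology is taken for $\langle c\rangle$, and we identify $\hat H^{-2}$ with $\hat H^0$. The image of $v'$ in $\coker\phi$ is $c$-invariant. Its class corresponds to that of $u$ under the double connecting isomorphism $\hat H^{-2}(\coker\phi)\cong\hat H^0(\ker\phi)$. This isomorphism is functorial in two-term complexes of cohomologically trivial modules. By fact 2) of \ref{etale}, we may compute it in Tate's sequence for a large set $S'$.

Let $Y_{S'}$ be the free abelian group on the places of $L$ above $S'$. By construction, Tate's class is compatible with the local fundamental classes \cite{Ta}. So the square
$$\begin{CD}
\hat H^{-2}(X_{S'})@>\sim>>\hat H^0(\cO_{L,S'}^\times)\\
@VVV@VVV\\
\hat H^{-2}(Y_{S'})@>\sim>>\hat H^0\bigl(\prod_{w\mid S'}L_w^\times\bigr)
\end{CD}$$
commutes. The lower map is the direct sum, over the places $w$ fixed by $c$, of the isomorphisms $\Z/2\cong\hat H^0(L_w^\times)$. For $w=\sigma^{-1}w_0$ with $\sigma\in A^c$, the latter group is $\R^\times/\R_{>0}$, and $u$ maps to the sign of $\sigma u$.
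\end{proof}

\begin{proposition}\label{key}
One has $\sgn(\varepsilon_N)=o_NV_N$ in $\F_2[A^c]$.
\end{proposition}

\begin{proof}
By Corollary \ref{unit} we have $\varepsilon_N=(1+c)v$ with $v=\xi_A\,\alpha^*(e_1)$. As $\xi_A$ and $\det_R\alpha$ are central,
$$\phi(v)=(1-c)\,\xi_A\,{\det}_R(\alpha)\,e_1.$$
Lemmas \ref{tate} and \ref{cong} give
$$\sgn(\varepsilon_N)=\xi_A\,{\det}_R\,\alpha\bmod\ft=o_N\ver(y),\qquad y=\xi_{\ab}\det\alpha_{\ab}\in\Z_2[G^{\ab}].$$

It remains to compute $\ver(y)$ modulo $2$. We have $(1-c)y=\xi_{\ab}\det\phi_{\ab}$. The value of this element at a linear character $\chi$ is $L_{S,\ell}(\chi^{-1},0)$. This is the definition of $\xi$ if $\phi$ is invertible on the $\chi$-part, and otherwise both numbers are zero. Let $\sum_by_b\langle\ell b\rangle^{-1}$ be the image of $y$ in the group ring of $\Gal(\Q(\mu_N)/\Q)$. Then \eqref{stick} gives
$$y_b-y_{-b}=h(b/N).$$
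By class field theory, the transfer factors through this Galois group and sends $\langle b\rangle$ to $\sigma_b$. So $\ver(y)$ is supported on $H_N$, and its coefficient at $\sigma_{\ell b}^{-1}$ is $y_b+y_{-b}\equiv h(b/N)\pmod2$. Thus $\ver(y)\equiv V_N$.
\end{proof}

\begin{lemma}\label{support}
The elements $o_N$ are compatible under projection as $N$ varies, and $o_N\in\F_2[H_N]$.
\end{lemma}

\begin{proof}
By Lemma \ref{cong}, $o_N$ depends only on the class of $\xi$ modulo $\Nrd(\Z_2[G]^\times)$. So the first claim follows from \ref{review}. Hence $o_N$ is supported on the image of $\Gal(K(N')/K)^c$ for every multiple $N'$ of $N$. By compactness, it is supported on the image of $\Gal(K^{\ab}/K)^c=(\A^\times/K^\times)^c$. By Hilbert's Theorem 90, this group consists of the classes of finite id\`eles of $\Q$, hence of the classes of $\hat\Z^\times$. Its image in $A$ is $H_N$.
\end{proof}

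We can now show that $o_N=1$. By Proposition \ref{key} and Lemma \ref{support}, $\sgn(\varepsilon_N)$ is supported on $H_N$. Lemma \ref{signs} then gives
$$(o_N-1)V_N=e\sum_{\sigma\in H_N}\sigma.$$
Apply this to $2N$ and project to level $N$. The map $H_{2N}\to H_N$ is two to one, so the right side becomes zero. Thus $(o_N-1)V_N=0$. The same holds for all $2^nN$, with the same $\ell$. Passing to the limit over $n$ and using Lemma \ref{nzd}, we find $o_N=1$.

By \ref{red}, this proves Theorem \ref{etnc} for $r=0$, and with it Theorem \ref{mc}.

\section{Proof for negative twists}

Let $p$ be arbitrary, let $j\ge1$, and keep the notation of \ref{real}. As in \cite{BG} and \cite{JL}, we descend from the main conjecture by twisting. Choose a presentation as in Theorem \ref{mc}, with a basis as in \ref{cramer}. We compute $\xi(L,j)$ for this presentation.

\subsection{Induced characters}
We now have $\xi(K(Np^n),0)=1$ for all $n$. By Corollary \ref{unit}, $\eta$ is the norm compatible system $(\varepsilon_{Np^n})_n$. Hence $\eta_{L,j}$ maps to $\varepsilon_N(j)$ in $H^1(\cO_{L,S},\Z_p(1+j))$. Every character of $A$ occurs exactly once in $\coker\phi_{L,j}\otimes\C_p=Y_L(j)\otimes\C_p$. So Lemma \ref{det} gives
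$$\Nrd(\Phi_{L,j})_A=\lambda_\infty(\varepsilon_N(j)).$$
The left side is invertible, and the leading term of $\Theta(z)$ at $z=-j$ is $\Theta'(-j)$. By Proposition \ref{lvalues} there is therefore a scalar $\kappa\in\C_p^\times$ such that
\begin{equation}\label{kappa}
\xi(L,j)_{\Ind\psi}=\kappa\qquad\text{for all }\psi.
\end{equation}

\subsection{Linear characters}
Let $\chi$ be a linear character of $G$ with $\chi(c)=-(-1)^j$. It does not occur in $Y_L(j)$, so
$$\Nrd(\Phi_{L,j})_\chi=\Nrd(\phi_{L,j})_\chi=(\chi\cdot\cyc^{-j})(\det\phi_{\ab}),$$
where $\det\phi_{\ab}\in\Z_p[[\cG^{\ab}]]$. By Theorem \ref{mc}, this determinant has the value $L_{S,\ell}(\chi'^{-1},0)$ at every character $\chi'$ of finite order. It is thus the Stickelberger measure. By the interpolation property of this measure \cite[Theorem 12.2]{Wa}, its value at $\chi\cdot\cyc^{-j}$ is $L_{S,\ell}(\chi^{-1},-j)$. Hence $\xi(L,j)_\chi=1$.

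If instead $\chi(c)=(-1)^j$, then $\Ind(\chi|_A)$ is the sum of $\chi$ and a character of the previous kind. So $\xi(L,j)_\chi=\kappa$ by \eqref{kappa}.

\subsection{End of the proof}
We have shown that $\xi(L,j)_\chi=\kappa^{m(\chi)}$ for every irreducible $\chi$, where $m(\chi)$ is the multiplicity of the eigenvalue $(-1)^j$ of $c$ on $V_\chi$. Theorem \ref{bgf} for the quadratic extension $K/\Q$ shows that $\kappa\in\Z_p^\times$. Then $(\kappa-1)/2$ lies in $\Z_p$, also for $p=2$. The element
$$x=1+\frac{\kappa-1}{2}\bigl(1+(-1)^jc\bigr)$$
is a unit of $\Z_p[G]$; its inverse is obtained by replacing $\kappa$ with $\kappa^{-1}$. It satisfies $\Nrd(x)=\xi(L,j)$. Since $p$ and the isomorphism $\C\cong\C_p$ were arbitrary, this completes the proof of Theorem \ref{etnc}.

\end{document}
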